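# Sharp bounds for very tight sampling in $L_p$ and for the proportional Dvoretzky–Rogers factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $n$-dimensional subspace of $L_p$ embeds into $\ell_p^m$, $m\le(1+\theta)n$, with distortion $O_p(\theta^{-1})$ if $1<p\le2$, and $O_p(\theta^{-1/p}\log^{1/p-1/2}(e/\theta))$ if $0<p\le1$. The embeddings are weighted point evaluations, and both bounds are optimal for such maps, including the logarithm. We also show that $Cn/\varepsilon^2$ points preserve $\|\cdot\|_p^p$ up to a factor $1\pm\varepsilon$, with one absolute constant for all $0<p\le2$. The same method gives the proportional Dvoretzky–Rogers factorization with constant $C\varepsilon^{-1/2}$. This is the optimal order, and it improves Giannopoulos' bound $C\varepsilon^{-1}$.

## 1. Results

### 1.1 Very tight embeddings

A *very tight* embedding places an $n$-dimensional subspace of $L_p$ in $\ell_p^m$ with $m\le(1+\theta)n$, for an arbitrary $\theta>0$. The best previous results are as follows.

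- For $1\le p<2$, Johnson and Schechtman [JS] obtained distortion $C(p,\theta)(\log n)^{1/p}$, and a dimension-free bound under an additional type assumption.
- For $0<p<1$, Cai and Sun [CS] obtained distortion $e^{C_p/\theta}(\log(n+2))^{1/p}$, and the lower bound $(4\theta)^{-(1/p-1/2)}$. They leave open whether the logarithm is needed, and whether the growth in $1/\theta$ is polynomial or exponential.
- For $p=2$, Batson, Spielman and Srivastava [BSS] showed that $\lceil\mu n\rceil$ weighted points give distortion $(\sqrt\mu+1)/(\sqrt\mu-1)$.
- Distortion $1+\varepsilon$ is possible with $Cn/\varepsilon^2$ points for $p=1$ (Reis and Rothvoss [RR2]). Dai and Kosov obtained $Cn/((p-1)^2\varepsilon^2)$ points for $1<p<2$ [DK1], and $C_pn\varepsilon^{-2/p}\log^{1/p}(2/\varepsilon)$ points for $0<p<1$ [DK2].

Let $X\subset L_p(\Omega)$ be finite-dimensional, over $\mathbb K=\mathbb R$ or $\mathbb C$, and fix representatives of a basis. A *sampling embedding* with $m$ points is a map
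$$f\mapsto (w_i^{1/p}f(\omega_i))_{i\le m}\in\ell_p^m,\qquad w_i\ge0.$$
Its distortion is the ratio of the largest to the smallest norm of the image of a unit vector. Let $D_p(\mu)$ be the infimum of those $D$ for which every such $X$ has a sampling embedding with at most $\mu\dim X$ points and distortion at most $D$.

**Theorem 1.** *Let $0<p\le2$. Up to factors depending only on $p$, for $0<\theta\le1$,*
$$
D_p(1+\theta)\asymp
\begin{cases}
\theta^{-1/p}\,\bigl(\log\frac e\theta\bigr)^{1/p-1/2},&0<p\le1,\\[2pt]
\theta^{-1},&1<p\le2,
\end{cases}
$$
*and $D_p(\mu)-1\asymp\mu^{-1/2}$ for $\mu\ge2$.*

This settles both questions left open in [CS]: the factor $\log n$ is unnecessary, and the growth in $1/\theta$ is polynomial. The lower bounds concern sampling embeddings. We do not determine the exact power of $\theta$ for arbitrary linear embeddings.

The upper bounds follow from two statements. For $1\le k\le n$ put
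$$
\beta(n,k)=\frac{\log^{1-p/2}(en/k)}{k}\quad(p\le1),\qquad
\beta(n,k)=\frac{n^{p-1}}{k^p}\quad(p>1).
$$

**Theorem 2.** *Let $0<p\le2$.*

*(a) For every $n$-dimensional $X\subset L_p$ and $0<\varepsilon\le\frac12$, there are at most $Cn/\varepsilon^2$ points and nonnegative weights such that*
$$\Bigl|\sum_i w_i|f(\omega_i)|^p-\|f\|_p^p\Bigr|\le\varepsilon\|f\|_p^p\qquad(f\in X).$$
*The constant $C$ is absolute.*

*(b) For every $n$-dimensional $X\subset\ell_p^M$ and integer $1\le k\le n$, there is a set $S$ of at most $n+k-1$ coordinates such that*
$$\|x\|_p^p\le C_pM\beta(n,k)\,\|x_S\|_p^p\qquad(x\in X).$$

In (a), the rate $\varepsilon^{-2}$ for $p<1$ and the uniformity in $p$ are new. Part (b) and the order of $D_p(1+\theta)$ are new for every $p<2$. For $1\le p<2$, some dimension-free bound at each fixed $\theta$ could presumably be extracted by combining [RR2, DK1] with [JS]; our contribution there is the sharp order. The lower bound for $\mu\ge2$ is a direct consequence of [AKW].

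### 1.2 Dvoretzky–Rogers factorization

**Theorem 3.** *Let $X$ be a real $n$-dimensional normed space and $0<\varepsilon<1$. There are $z_1,\dots,z_t\in X$, with $t\ge(1-\varepsilon)n$, such that*
$$
\max_i|a_i|\le\Bigl\|\sum_i a_iz_i\Bigr\|\le\frac{C}{\sqrt\varepsilon}\Bigl(\sum_i a_i^2\Bigr)^{1/2}\qquad(a\in\mathbb R^t).
$$
*The order $\varepsilon^{-1/2}$ is optimal.*

Bourgain and Szarek [BS] proved this factorization with some constant $C(\varepsilon)$. Szarek and Talagrand [ST] obtained $C\varepsilon^{-2}$, and Giannopoulos [Gi] obtained $C\varepsilon^{-1}$; see also Youssef [Yo]. Its original application was to the Banach–Mazur distance to the cube, which has recently been bounded by $O(n^{2/3})$ [FNY]; see also [Fr]. We know of no earlier improvement on $C\varepsilon^{-1}$ for the factorization itself.

Polynomial lower bounds come from Gluskin-type spaces [Sz1, Ru]. We include a short proof of optimality by that method, and claim novelty in Theorem 3 only for the upper bound.

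### 1.3 Method

All the upper bounds come from one principle, Proposition 5: a convex set of nonnegative vectors can be sparsified if its *bounded part* has small Gaussian width. Its proof adapts the dyadic symmetrization and partial colouring of [RR2]. We estimate the widths with stable random variables, in the spirit of Maurey's factorization theory.

For Theorems 2(b) and 3 we first choose a basis of maximal determinant. The remaining problem then behaves as if its dimension were $k$ rather than $n$. The determinant estimate used for this is modelled on one from discrepancy theory [MNT].

## 2. Notation and quoted results

The constants $C,c>0$ are absolute, and $C_p,c_p>0$ depend only on $p$. Products of vectors, and scalar functions of vectors such as $|x|^p$, are taken coordinatewise. A subscript $I$ denotes restriction to the coordinates in $I$, and $P_F$ is the orthogonal projection onto $F$. For a standard Gaussian vector $g$, put
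$$\mathcal W(A)=\mathbb E\sup_{a\in A}\langle g,a\rangle .$$

The first five facts are standard; see [LT, Ve].

**(F1) Sudakov–Fernique.** If $\Phi$ is $L$-Lipschitz on $A$, then $\mathcal W(\Phi(A))\le L\,\mathcal W(A)$.

**(F2) Sudakov.** A bounded set $A$ has a Euclidean $r$-net of size at most $\exp(C\mathcal W(A)^2/r^2)$.

**(F3) Concentration.** If $A_1,\dots,A_J\subset[0,1]^N$, then $\mathcal W(\bigcup A_j)\le\max_j\mathcal W(A_j)+\sqrt{2N\log J}$. If $\mathbb P(g\in K)\ge e^{-t}$, then $\mathbb E\operatorname{dist}(g,K)\le\sqrt{2t}$.

**(F4) Šidák.** For centred jointly Gaussian variables, $\mathbb P(\forall i:|\xi_i|\le t_i)\ge\prod_i\mathbb P(|\xi_i|\le t_i)$.

**(F5) Dudley's VC bound.** If $F\subset\mathbb R^N$ is a subspace of dimension $d$, then $\mathcal W(\{1_{\{x>0\}}:x\in F\})\le C\sqrt{dN}$.

**(F6) Partial colouring** ([RR1, Theorem 9], in the form stated in [RR2]). For every $b>0$ there is $C(b)$ with the following property. If $K\subset[-1,1]^N$ is a symmetric convex body of volume at least $b^N$, then $C(b)K\cap[-1,1]^N$ contains a point with at least $N/2$ coordinates in $\{\pm1\}$.

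**(F7) Small singular values** [Sz2, Theorem 1.2]. Let $\Gamma$ be an $N\times N$ standard Gaussian matrix and $1\le j\le N/2$. With probability at least $1-Ce^{-cj^2}$, there is a $j$-dimensional subspace on which $\|\Gamma z\|_2\le CjN^{-1/2}\|z\|_2$.

## 3. A sparsification principle

**Lemma 4.** *Let $V\subset[0,\infty)^N$ be convex with $0\in V$, and let $\eta>0$. Suppose that $\mathcal W(V_I\cap[0,1]^I)\le\eta N$ for every nonempty $I\subset[N]$. Then there is $s\in[-1,1]^N$, with at least $N/4$ coordinates equal to $-1$, such that*
$$|\langle s,v\rangle|\le C\eta(\|v\|_1+N)\qquad(v\in V).$$

*Proof.* Put $a=6\eta N$. For $u\in[0,\infty)^I$ define the symmetric compact convex set
$$K_I(u)=\{s\in[-1,1]^I:\ |\langle s,v\rangle|\le\langle u,v\rangle+a\ \text{ for all }v\in V_I\}.$$
It increases with $u$. Write $K(u)=K_{[N]}(u)$.

*Step 1: for each nonempty $I$ there is $u\ge0$ with $\|u\|_1\le3a$ and $\operatorname{vol}K_I(u)\ge16^{-|I|}$.*

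Let $s$ be uniform on $[-1,1]^I$. Symmetry and the usual comparison with Gaussian averages give
$$\mathbb E\sup_{v\in V_I\cap[0,1]^I}|\langle s,v\rangle|\le2\sqrt{\pi/2}\,\eta N\le a/2 .$$
So the supremum is at most $a$ with probability at least $1/2$.

For such an $s$, maximize $\pm\langle s,v\rangle$ over $V_I$ subject to the constraints $v_i\le1$. The point $0$ is strictly feasible. Lagrange duality therefore gives $u^\pm\ge0$ with
$$\pm\langle s,v\rangle-\langle u^\pm,v\rangle+\|u^\pm\|_1\le a\qquad\text{for all }v\in V_I.$$
Taking $v=0$ shows that $\|u^\pm\|_1\le a$.

Round the coordinates of $u^++u^-$ up to multiples of $a/|I|$. The result $u$ satisfies $s\in K_I(u)$ and $\|u\|_1\le3a$. There are at most $\binom{4|I|}{|I|}\le16^{|I|}$ such vectors. The corresponding sets $K_I(u)$ cover a set of volume at least $2^{|I|}/2\ge1$, which proves Step 1.

*Step 2: $\operatorname{vol}K(\frac{4a}N\mathbf 1)\ge2^{-12N}$.*

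We have $K(tu+(1-t)u')\supset tK(u)+(1-t)K(u')$ for $0\le t\le1$. By Brunn–Minkowski, the set
$$\mathcal U=\{u\ge0:\operatorname{vol}K(u)\ge2^{-12N}\}$$
is convex.

Let $b$ be a probability vector, and order the coordinates so that $b_i\le1/i$. Partition $[N]$ into the blocks $I_j=\{i:N2^{-j}<i\le N2^{1-j}\}$, $j\ge1$, omitting empty ones. Take $u^{(j)}$ from Step 1 for $I_j$, and let $u$ equal $4^{-j}u^{(j)}$ on $I_j$. Since $\sum_j4^{-j}\le1$,
$$K(u)\supset\prod_j4^{-j}K_{I_j}(u^{(j)}).$$
As $\sum_j j|I_j|\le4N$, this product has volume at least $16^{-N}4^{-4N}=2^{-12N}$. Thus $u\in\mathcal U$, and
$$\langle b,u\rangle\le\sum_j4^{-j}\,\frac{2^j}{N}\,3a\le\frac{3a}N .$$

If $\mathcal U$ missed the open convex set $\{u\in\mathbb R^N:\max_iu_i<4a/N\}$, separation would give a probability vector $b$ with $\langle b,\cdot\rangle\ge4a/N$ on $\mathcal U$. We have just excluded this. Step 2 follows by monotonicity.

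Finally, apply (F6) to $K(\frac{4a}N\mathbf 1)$ and replace $s$ by $-s$ if necessary. ∎

**Proposition 5.** *Let $V\subset[0,\infty)^M$ be convex with $0\in V$. Let $k,K\ge1$ and $0<\alpha\le\frac12$. Suppose that for every integer $N\ge k$, and every $\lambda\in[0,1]^M$ with at most $N$ nonzero entries,*
$$\mathcal W\bigl((\lambda V)\cap[0,1]^M\bigr)\le KN(k/N)^\alpha.\tag{1}$$
*Then for each $0<\varepsilon\le\frac12$ there is a vector $w$ with at most $C(K,\alpha)k\varepsilon^{-1/\alpha}$ nonzero entries such that $0\le w_i\le\max(1,M/k)$ and*
$$\bigl|\langle w,v\rangle-\|v\|_1\bigr|\le\varepsilon(\|v\|_1+M)\qquad(v\in V).\tag{2}$$

*Proof.* Put $N_*=C_*k\varepsilon^{-1/\alpha}$, where $C_*=C_*(K,\alpha)\ge8$ will be large. Start with $w=\mathbf 1$. We maintain $\|w\|_1\le2M$, and perform the following step as long as $w$ has $r>N_*$ nonzero entries.

Let $T$ index the $N=\lceil r/2\rceil$ smallest positive weights. Each of them is at most $W=4M/r$. Put $\lambda=w1_T/W$ and
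$$V'=\lambda V+[0,1]\lambda\subset[0,\infty)^T.$$
By nonnegativity, and by (1) applied to $\lambda1_I$, every $I\subset T$ satisfies
$$\mathcal W(V'_I\cap[0,1]^I)\le KN(k/N)^\alpha+\sqrt N\le2KN(k/N)^\alpha .$$
Take $s$ from Lemma 4 and replace $w_i$ by $w_i(1+s_i)$ for $i\in T$. Since $WN\le4M$, the new vector $w'$ satisfies
$$|\langle w'-w,v\rangle|\le\eta_r(\langle w,v\rangle+4M)\quad(v\in V\cup\{\mathbf 1\}),\qquad \eta_r=CK(k/r)^\alpha .$$

The support of $w'$ has size at most $7r/8$. So for large $C_*$, the numbers $\eta_r$ over all steps performed sum to at most $\varepsilon/10$. Hence $\langle w,v\rangle+4M$ always stays within a factor $1\pm\varepsilon/5$ of its initial value. For $v=\mathbf 1$ this maintains $\|w\|_1\le2M$, and for $v\in V$ it gives (2). Every altered weight is at most $2W\le8M/N_*\le M/k$. ∎

When verifying (1), we regard $\lambda V$ as a subset of $\mathbb R^N$ by deleting or adding zero coordinates.

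## 4. Three lemmas

Let $\varphi(t)=1-e^{-t^2/2}$. This function is $1$-Lipschitz and takes values in $[0,1]$.

Fix $0<p\le2$. A real random vector $\xi$ *represents* $v\in[0,\infty)^N$ if $\mathbb Ee^{\mathrm it\xi_i}=e^{-v_i|t|^p}$ for all $i$ and $t$. Let $\zeta_1,\zeta_2,\dots$ be independent variables with characteristic function $e^{-|t|^p}$. For finitely many $x_l\in\mathbb R^N$,
$$\sum_l\zeta_lx_l\quad\text{represents}\quad\sum_l|x_l|^p.\tag{3}$$

**Lemma 6.** *Let $V\subset[0,\infty)^N$ and $A\subset\mathbb R^N$. Suppose each $v\in V$ is represented by some $\xi$ for which there is an $A$-valued random vector $\xi'$ with $\|\mathbb E\varphi(\xi)-\mathbb E\varphi(\xi')\|_2\le\delta\sqrt N$. Then*
$$\mathcal W(V\cap[0,1]^N)\le C\bigl(\mathcal W(\varphi(A))+\delta N\bigr).$$
*Such a $\xi'$ exists, in particular, if $0\in A$ and $\mathbb P(\xi\notin A)\le\delta$.*

*Proof.* Let $g_0$ be a scalar standard Gaussian and put $h(u)=\mathbb E(1-e^{-u|g_0|^p})$. Since $\varphi(t)=\mathbb E(1-e^{\mathrm ig_0t})$, we have $\mathbb E\varphi(\xi)=h(v)$. So $h(v)$ lies within $\delta\sqrt N$ of the closed convex hull of $\varphi(A)$, and
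$$\mathcal W(h(V))\le\mathcal W(\varphi(A))+\delta N .$$
On $[0,1]$ we have $h'\ge e^{-4}\,\mathbb P(1\le|g_0|\le2)$, uniformly in $p$. Apply (F1) to $h^{-1}$. For the last assertion take $\xi'=\xi1_{\{\xi\in A\}}$. ∎

**Lemma 7.** *Let $d\ge1$, and let $\mathcal F$ be a union of at most $e^d$ subspaces of $\mathbb R^N$, each of dimension at most $d$. If $Z\subset\mathbb R^N$ is bounded and contains $0$, then*
$$\mathcal W(\varphi(\mathcal F+Z))\le C\sqrt{dN}+C\sqrt{N\,\mathcal W(Z)}.$$

*Proof.* We have
$$\varphi(x)=\int_0^\infty(1_{\{x>t\}}+1_{\{-x>t\}})\,\varphi'(t)\,dt.$$
For a single subspace $F$, applying (F5) to $F+\mathbb R\mathbf 1$ therefore gives $\mathcal W(\varphi(F))\le C\sqrt{(\dim F+1)N}$.

By (F2), $Z$ has a net of radius $r=\mathcal W(Z)^{1/2}$ and size at most $e^{C\mathcal W(Z)}$. (If $\mathcal W(Z)=0$, then $Z=\{0\}$.) Each point of $\varphi(\mathcal F+Z)$ is within $r$ of a set $\varphi(F+\mathbb Rz)$, where $F$ is one of the subspaces and $z$ is a net point. This approximation changes the width by at most $r\sqrt N$. Apply (F3) to the union of these sets. ∎

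A set $\mathcal R\subset\mathbb K^N$ has *bounded minors* if all minors of all matrices with columns in $\mathcal R$ have modulus at most one. This property survives deleting coordinates, adding zero coordinates, and multiplying coordinates by numbers in $[0,1]$.

**Lemma 8.** *Let $\mathcal R\subset\mathbb K^N$ be compact with bounded minors. For every integer $k\ge1$ there is a subspace $F$ with $\dim F\le2k$ such that*
$$\operatorname{dist}(r,F)\le4\sqrt{N/k}\qquad(r\in\mathcal R).$$

*Proof.* We may assume $k<N$. Let $\Sigma=\sum_j\nu_jr_jr_j^*$ be a convex combination with $r_j\in\mathcal R$. Let $\mu_1\ge\mu_2\ge\cdots$ be its eigenvalues, and let $R$ be the matrix with columns $r_j$. By Cauchy–Binet, the $l$-th elementary symmetric function of the eigenvalues equals the sum below. Hence
$$
\mu_l^{\,l}\le\sum_{|I|=|J|=l}|\det R_{IJ}|^2\prod_{j\in J}\nu_j\le\binom Nl\frac1{l!}\le\Bigl(\frac{e^2N}{l^2}\Bigr)^l .
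$$
It follows that
$$\min_{0\preceq Q\preceq \mathrm{Id},\ \operatorname{tr}Q=k}\operatorname{tr}\bigl((\mathrm{Id}-Q)\Sigma\bigr)=\sum_{l>k}\mu_l\le e^2N/k .$$
By the minimax theorem, one $Q$ satisfies this bound for every $\Sigma$. Let $F$ be spanned by its eigenvectors with eigenvalue greater than $1/2$. Then $\dim F\le2k$ and $P_{F^\perp}\preceq2(\mathrm{Id}-Q)$. Taking $\Sigma=rr^*$ and using $2e^2\le16$ finishes the proof. ∎

## 5. Upper bounds

### 5.1 Proof of Theorem 2(a)

We first reduce to finitely many points. Let $a(\omega)=(f_j(\omega))_{j\le n}$ for a basis of $X\subset L_p(\nu)$. Push the finite measure $\|a\|_2^p\,d\nu$ to the unit sphere by the map $a/\|a\|_2$. Partition the sphere into finitely many small Borel cells. For each cell of mass $b>0$, choose a point $\omega$ mapped into it and give it weight $b/\|a(\omega)\|_2^p$. By uniform continuity and compactness, this approximates $\|\cdot\|_p^p$ on $X$ with arbitrarily small relative error. So we may assume $X\subset\ell_p^M$.

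Suppose $X$ is real, and let $V$ be the convex cone generated by $\{|x|^p:x\in X\}$. By (3), every element of $\lambda V$ is represented by a random vector in the subspace $\lambda^{1/p}X$. Lemmas 6 and 7 give (1) with $k=n$, $\alpha=\frac12$ and an absolute $K$. Apply Proposition 5. Since $V$ is a cone, the term $M$ in (2) disappears by scaling.

If $X$ is complex, apply the real case to $\operatorname{Re}X$, which has dimension at most $2n$. Then use
$$\int_0^{2\pi}|\operatorname{Re}(e^{\mathrm it}z)|^p\,dt=c_p|z|^p\qquad(z\in\mathbb C).\tag{4}$$
∎

### 5.2 Adding $O(k)$ coordinates

**Proposition 9.** *Let $R$ be a real $M\times n$ matrix, and let $1\le k\le\min(n,M)$ be an integer. Suppose that whenever $\lambda\in[0,1]^M$ has at most $N$ nonzero entries, all columns of $\operatorname{diag}(\lambda)R$ lie within distance $4\sqrt{N/k}$ of some subspace of dimension at most $4k$. Then there is $U\subset[M]$ with $|U|\le C_pk$ such that*
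$$\|Ry\|_p^p\le2M\beta(n,k)\bigl(\|(Ry)_U\|_p^p+\|y\|_p^p\bigr)\qquad(y\in\mathbb R^n).$$

*Proof.* Write $\beta=\beta(n,k)$ and $L=\log(en/k)$. Consider the convex set of finite sums
$$V=\Bigl\{\sum_l|Ry_l|^p:\ \sum_l\|y_l\|_p^p\le1/\beta\Bigr\}.$$
It suffices to prove (1) with $K=C_p$ and $\alpha=\frac16$. Indeed, Proposition 5 with $\varepsilon=\frac12$, applied to $v=|Ry|^p/(\beta\|y\|_p^p)$, then gives
$$\|Ry\|_p^p\le2\sum_iw_i|(Ry)_i|^p+M\beta\|y\|_p^p .$$
Here $w_i\le M/k\le M\beta$, so we may take $U=\operatorname{supp}w$.

To prove (1), absorb $\lambda^{1/p}$ into the rows of $R$ and work in $\mathbb R^N$. There is a subspace $F$ with $\dim F\le4k$ such that the columns of $R'=P_{F^\perp}R$ have norm at most $\rho=4\sqrt{N/k}$. The coordinates of $b=R'^{\mathsf T}g$ are therefore centred Gaussians with standard deviation at most $\rho$. Put $\delta=(k/N)^{1/6}$. We must show that
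$$\mathcal W(V\cap[0,1]^N)\le C_p\delta N.\tag{5}$$

For $v=\sum_l|Ry_l|^p\in V$, put $y=\sum_l\zeta_ly_l$. Then $Ry$ represents $v$. The coordinate $y(j)$ is distributed as $\sigma_j\zeta_1$, where $\sum_j\sigma_j^p\le1/\beta$.

For $p\ne1$ we will find $\mathcal F$ and $Z$ as in Lemma 7, independent of $v$, such that
$$\mathbb P(Ry\notin\mathcal F+Z)\le\delta,\qquad d\le C_pk/\delta,\qquad\mathcal W(Z)\le C_p\rho k/\delta.\tag{6}$$
Since $k=\delta^6N$ and $\rho k=4\delta^3N$, Lemmas 6 and 7 then give (5).

**Case $1<p\le2$.** Let $q=(1+p)/2$, with conjugate exponent $q'$. Since $\mathbb E|\zeta_1|^q<\infty$, Hölder's inequality gives
$$\mathbb E\|y\|_q\le C_pn^{1/q-1/p}\beta^{-1/p}=C_pkn^{-1/q'}.$$
So, with probability at least $1-\delta$, $y$ lies in the $\ell_q$-ball $Y$ of radius $C_pkn^{-1/q'}/\delta$. Also $\mathbb E\|b\|_{q'}\le C_p\rho n^{1/q'}$. Thus (6) holds with $\mathcal F=F$ and $Z=R'Y$.

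**Case $0<p<1$.** Integrating the bound $\mathbb P(|\zeta_1|>t)\le C_pt^{-p}$ gives
$$\mathbb E\sum_j\min\bigl(|y(j)|/\sqrt L,\,1\bigr)\le C_pL^{-p/2}/\beta=C_pk/L .$$
With probability at least $1-\delta$, the sum is at most $s=C_pk/(\delta L)$. In that event $y$ is the sum of a vector with at most $s$ nonzero entries and a vector in
$$Y=\{u:\|u\|_\infty\le\sqrt L,\ \|u\|_1\le s\sqrt L\}.$$

Let $\mathcal F$ be the union of the subspaces spanned by $F$ and at most $s$ columns of $R$, and let $Z=R'Y$. These subspaces have dimension at most $4k+s$. Their number is at most
$$\sum_{j\le s}\binom nj\le(n/k)^s(1+k/n)^n\le e^{sL+k}.$$
So we may take $d\le C_pk/\delta$.

Put $\tau=2\rho\sqrt L$. We have
$$\langle b,u\rangle\le\tau\|u\|_1+\|u\|_\infty\sum_j(|b_j|-\tau)_+,\qquad \mathbb E(|b_j|-\tau)_+\le\rho e^{-2L}.$$
Hence $\mathcal W(Z)\le2\rho sL+\rho n\sqrt L\,e^{-2L}\le C_p\rho k/\delta$. This proves (6).

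**Case $p=1$.** We use a distributional form of the contraction principle. For any family of vectors $x^\iota\in\mathbb R^N$ and real numbers $t_\iota$,
$$\mathbb P(\forall\iota:\langle g,|x^\iota|\rangle\le t_\iota)\ \ge\ \mathbb P(\forall\iota:\langle g,x^\iota\rangle\le t_\iota).\tag{7}$$
To prove this, insert absolute values in one coordinate $i$ at a time, conditioning on the other coordinates of $g$. Constraints with $x_i^\iota=0$ are unchanged. The remaining constraints originally read $-a_-\le g_i\le a_+$, for some extended reals $a_\pm$. Afterwards they read $g_i\le\min(a_-,a_+)$. By the symmetry of $g_i$, the second event is at least as likely as the first.

Put $\gamma=(k/N)^{1/4}$. The variances of the coordinates of $P_Fg$ sum to at most $4k$. A scalar standard Gaussian $g_0$ satisfies $\mathbb P(|g_0|\le t)\ge e^{-C/t^2}$ and $\mathbb P(|g_0|>t)\le e^{-t^2/2}$ for all $t>0$. So (F4) gives
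$$\mathbb P\bigl(\|P_Fg\|_\infty\le\gamma,\ \|b\|_\infty\le\rho\sqrt{2L}\bigr)\ge e^{-Ck/\gamma^2}(1-e^{-L})^n\ge e^{-C'k/\gamma^2}.$$
On this event, for every $u\in\mathbb R^n$,
$$\langle g,Ru\rangle=\langle P_Fg,Ru\rangle+\langle b,u\rangle\le\gamma\|Ru\|_1+\rho\sqrt{2L}\,\|u\|_1 .$$
By (7), the set
$$\mathcal K=\{s:\langle s,|Ru|\rangle\le\gamma\|Ru\|_1+\rho\sqrt{2L}\,\|u\|_1\text{ for all }u\}$$
has Gaussian measure at least $e^{-C'k/\gamma^2}$.

Now $1/\beta=k/\sqrt L$. So every $s\in\mathcal K$ and $v\in V\cap[0,1]^N$ satisfy $\langle s,v\rangle\le\gamma N+\sqrt2\rho k$. By (F3),
$$\mathcal W(V\cap[0,1]^N)\le\gamma N+\sqrt2\rho k+\sqrt N\,\mathbb E\operatorname{dist}(g,\mathcal K)\le C\gamma N\le C\delta N .$$
This is (5). ∎

### 5.3 Proof of Theorem 2(b)

Write $X$ as the range of an $M\times n$ matrix $A$. Choose a set $B$ of $n$ rows maximizing $|\det A_B|$, and put $R=AA_B^{-1}$. Then $R_B=\mathrm{Id}$, and $x=Rx_B$ for $x\in X$. Every minor of $R$ is zero or, up to sign, an $n\times n$ minor of $R$: append suitable rows of $R_B$. By maximality, the columns of $R$ have bounded minors.

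Let $1\le j\le n$. In the real case, Lemma 8 and Proposition 9 give a set $U$ with $|U|\le C_p'j$ such that
$$\|x\|_p^p\le CM\beta(n,j)\|x_{B\cup U}\|_p^p\qquad(x\in X).\tag{8}$$
We may assume $C_p'\ge1$.

In the complex case, apply Proposition 9 to the real matrix $(\operatorname{Re}R,\,-\operatorname{Im}R)$, which has $2n$ columns. Its hypothesis holds with the subspace $\operatorname{Re}F$, where $F$ comes from Lemma 8. Replace $x$ by $e^{\mathrm it}x$ and average using (4). Since $\beta(2n,j)\le2\beta(n,j)$, we again obtain (8).

If $k-1\ge C_p'$, take $j=\lfloor(k-1)/C_p'\rfloor$. Then $|B\cup U|\le n+k-1$ and $\beta(n,j)\le C_p\beta(n,k)$.

Otherwise take $S=B$. The entries of $R$ have modulus at most one, so
$$\|x\|_p^p\le M\|x_B\|_1^p\le M\max(1,n^{p-1})\|x_B\|_p^p .$$
This suffices, because $k$ is now bounded in terms of $p$. ∎

### 5.4 The upper bounds in Theorem 1

Apply Theorem 2(a) with $\varepsilon=\frac12$ to reach $M\le Cn$ points. Then apply Theorem 2(b) with $k=\lceil\theta n\rceil$. This uses at most $n+k-1\le(1+\theta)n$ points. The distortion is at most $C_p(n\beta(n,k))^{1/p}$, which gives the stated bound because $n/k\le1/\theta$.

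For large $\mu$, use Theorem 2(a) with $\varepsilon=\sqrt{C/\mu}$. For bounded $\mu\ge2$, use $D_p(\mu)\le D_p(2)$. ∎

### 5.5 The upper bound in Theorem 3

Let $E=X^*$. Choose $n$ points of its unit ball $B_E$ with maximal absolute determinant, and use them as the standard basis $e_1,\dots,e_n$. Then $B_E$ has bounded minors. For an integer $k\ge1$ put
$$\mathcal S=\operatorname{conv}\{xx^{\mathsf T}:x\in B_E\},\qquad
V=\{(k\Sigma'_{ii})_{i\le n}:\ 0\preceq\Sigma'\preceq\Sigma\text{ for some }\Sigma\in\mathcal S\}.$$
The set $V$ is convex and contains $0$.

We verify (1) with $\alpha=\frac14$. Given $\lambda$ and $N\ge k$, put $\Lambda=\operatorname{diag}(\sqrt\lambda)$ and $j=\lceil\sqrt{kN}\rceil$. Lemma 8 gives a subspace $F$ with $\dim F\le2j$ and $\operatorname{dist}(\Lambda x,F)^2\le16N/j$ for all $x\in B_E$.

Let $v\in V$ come from $\Sigma'\preceq\Sigma$. A centred Gaussian vector $\xi$ with covariance $2k\Lambda\Sigma'\Lambda$ represents $\lambda v$, with $p=2$. Moreover,
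$$\mathbb E\|\xi-P_F\xi\|_2^2\le2k\operatorname{tr}(P_{F^\perp}\Lambda\Sigma\Lambda)\le32\sqrt{kN}.$$
Lemmas 6 and 7, with $A=F$ and $\xi'=P_F\xi$, give (1) with an absolute $K$.

Apply Proposition 5 with accuracy $\frac12$, and let $U=\operatorname{supp}w$. Then $|U|\le C_1k$. By (2), every $v\in V$ that vanishes on $U$ has $\|v\|_1\le n$.

Fix $\Sigma\in\mathcal S$, and take a centred Gaussian vector with covariance $\Sigma$. Subtract from it its conditional expectation given its coordinates in $U$, which is a linear function of those coordinates. The residual vanishes on $U$ and has covariance $\Sigma'\preceq\Sigma$. Hence $\operatorname{tr}\Sigma'\le n/k$. In other words, there is a linear map $W:\mathbb R^n\to\mathbb R^{U^c}$ with
$$We_i=e_i\quad(i\notin U),\qquad\operatorname{tr}(W\Sigma W^{\mathsf T})\le n/k .$$

The maps satisfying the first condition form an affine space. The trace is convex in $W$ and linear in $\Sigma$, and $\mathcal S$ is compact and convex. By Sion's minimax theorem, one such $W$ satisfies $\|Wx\|_2^2\le2n/k$ for all $x\in B_E$.

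The rows $z_i$ of $W$, $i\notin U$, are elements of $E^*=X$. They are biorthogonal to the vectors $e_i\in B_E$, $i\notin U$. Therefore
$$\max_i|a_i|\le\Bigl\|\sum_ia_iz_i\Bigr\|\le\sqrt{2n/k}\,\|a\|_2 .$$
If $\varepsilon n\ge C_1$, take $k=\lfloor\varepsilon n/C_1\rfloor$. Otherwise take $U=\varnothing$ and $W=\mathrm{Id}$. Since $B_E\subset[-1,1]^n$, this gives the constant $\sqrt n\le\sqrt{C_1/\varepsilon}$. ∎

## 6. Lower bounds

Throughout this section $n$ is even and tends to infinity, with all other parameters fixed. Let $G$ be an $M\times n$ standard Gaussian matrix with rows $g_i$, where $M=An$ and $A$ is a large absolute integer.

By standard Gaussian estimates and the VC uniform law of large numbers [Ve], the following hold together with probability at least $\frac12$:

- $\|G\|\le C\sqrt n$, and $\|g_i\|_2\ge\sqrt n/2$ for all $i$;
- for every unit vector $z$, at least $M/2$ rows satisfy $|\langle g_i,z\rangle|\ge\frac12$.

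Call this event $\mathcal E$. On $\mathcal E$, for $0<p\le2$,
$$c_pn^{1/p}\|z\|_2\le\|Gz\|_p\le C_pn^{1/p}\|z\|_2.\tag{9}$$
The further events used below have probability tending to one, so they intersect $\mathcal E$.

It suffices to treat small $\theta$ and $\varepsilon$, since the constants being bounded below are at least one. Complex examples for Theorem 1 are obtained by complexifying real ones.

### 6.1 Sampling with $(1+\theta)n$ points

Let $X=G\mathbb R^n\subset\ell_p^M$, $k=\lceil\theta n\rceil$ and $N=n/2$. After merging repeated points, adding zero weights and rescaling, a sampling embedding has the form
$$Tz=(w_i^{1/p}\langle g_i,z\rangle)_{i\in S},\qquad|S|=n+k,\qquad\sum_iw_i=n .$$
On $\mathcal E$, averaging $\|Tz\|_p^p$ over the unit sphere gives a unit vector $z$ with $\|Tz\|_p\ge c_pn^{1/p}$.

Let $J\subset S$ index the $N$ smallest weights. Each of them is at most $2$. Let $\Gamma$ be the restriction of $G_J$ to the kernel of $G_{S\setminus J}$. By (9), the distortion is at least
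$$c_pn^{1/p}\Big/\min_{\|z\|_2=1}\|\Gamma z\|_p.\tag{10}$$

For fixed $(S,J)$, $\Gamma$ is an $N\times(N-k)$ standard Gaussian matrix. There are at most $3^M$ pairs $(S,J)$. So it suffices to bound the minimum in (10) outside an event of probability $o(3^{-M})$. We call such events *negligible*.

Let $j=bk$, where $b=b(p)$ is a positive integer chosen below, and take $\theta$ small in terms of $b$. Complete $\Gamma$ to a square Gaussian matrix and apply (F7) with $j+k$. Outside a negligible event, $\Gamma$ has $j$ singular values at most $Cj/\sqrt N$.

**Case $1<p\le2$.** Take $b=1$. By Hölder's inequality, the minimum in (10) is at most $CkN^{1/p-1}$. The distortion is therefore at least $c_p/\theta$.

**Case $0<p\le1$.** The left singular vectors belonging to the $j$ smallest singular values span a uniformly distributed subspace of $\mathbb R^N$. After enlarging the probability space, we may write it as the row space of a $j\times N$ standard Gaussian matrix $H$. Put $Q=H/\sqrt j$. Outside a negligible event, $\|H\|\le C_2\sqrt N$ for an absolute $C_2\ge1$, and consequently
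$$\|Q\Gamma z\|_2\le C\sqrt j\,\|z\|_2\qquad\text{for all }z.\tag{11}$$
We look for a vector in the range of $\Gamma$ that is small in $\ell_p$ but has a large image under $Q$.

*A family of sparse vectors.* Put $L=\log(e/\theta)$ and $s=\lceil8j/L\rceil$. Take $s$ disjoint blocks of $\lfloor N/s\rfloor$ coordinates. Let $\mathcal Y$ consist of the unit vectors with exactly one nonzero entry, equal to $\pm s^{-1/2}$, in each block. Let $\pi$ be the uniform measure on $\mathcal Y$.

Two elements at distance less than one agree on more than $s/2$ blocks. For small $\theta$ we have $\lfloor N/s\rfloor\ge4e^{L/2}$. So every open ball of radius $\frac12$ has $\pi$-measure at most
$$2^s\lfloor N/s\rfloor^{-s/2}\le e^{-2j}.$$
The unit ball of a subspace $F$ of dimension at most $r$ has a $\frac14$-net of size at most $9^r$. Hence
$$\pi\{y:\operatorname{dist}(y,F)<\tfrac14\}\le9^re^{-2j}.\tag{12}$$

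*The images under $Q$ are spread out.* Fix $y_0\in\mathcal Y$, and sample $y_1,\dots,y_r$ from $\pi$, independently of each other and of $Q$. Suppose that $y_i$ is at distance at least $\frac14$ from the span of $y_0,\dots,y_{i-1}$. Conditionally on these vectors and on $Qy_0,\dots,Qy_{i-1}$, the vector $Qy_i$ is then Gaussian with covariance at least $\mathrm{Id}/(16j)$. It lies in a given ball of radius $\eta$ with probability at most $(C\eta)^j\le e^{-2j}$, for a small absolute $\eta\in(0,1)$.

Combining this with (12) successively for $i=1,\dots,r$ gives
$$\mathbb E\Bigl[\pi\{y:\|Q(y-y_0)\|_2\le\eta\}^r\Bigr]\le(2\cdot9^re^{-2j})^r .$$
Fix an integer $r\ge10A/\theta$, so that $rj\ge10M$. Apply Markov's inequality and a union bound over the at most $3^N$ choices of $y_0$. Outside a negligible event,
$$\pi\{y:\|Q(y-y_0)\|_2\le\eta\}\le e^{-j}\qquad\text{for every }y_0\in\mathcal Y.\tag{13}$$

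Also $\int\|Qy\|_2^2\,d\pi\le2\|Q\|_{\mathrm{HS}}^2/N\le2C_2^2$. So at least half of $\mathcal Y$ satisfies $\|Qy\|_2\le2C_2$. By (13), that half contains at least $e^j/2$ points whose images under $Q$ are $\eta$-separated.

*Pigeonholing in the quotient.* These points lie in the unit ball of the $p$-norm
$$\|y\|_*=\max\bigl(s^{1/2-1/p}\|y\|_p,\ \|Qy\|_2/(2C_2)\bigr).$$
The quotient $\mathbb R^N/\operatorname{range}\Gamma$ has dimension $k$. Put $\delta=\eta/(4C_2)$. By volume comparison, a subset of the quotient unit ball with mutual distances greater than $\delta$ has at most $(1+2\delta^{-p})^{k/p}$ elements.

Choose $b=b(p)$ so large that $e^{bk}/2$ exceeds this number. Then there are two distinct points $y',y''$ of our family, and a vector $u$ with $\|u\|_*\le\delta$, such that $y'-y''-u=\Gamma z$ for some $z$. This vector satisfies
$$\|Q\Gamma z\|_2\ge\eta/2,\qquad\|\Gamma z\|_p\le3^{1/p}s^{1/p-1/2}.$$
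By (11),
$$\frac{\|\Gamma z\|_p}{\|z\|_2}\le C_p\sqrt j\,s^{1/p-1/2}\le C_p(\theta n)^{1/p}L^{1/2-1/p}.$$
Substituting into (10) gives distortion at least $c_p\theta^{-1/p}L^{1/p-1/2}$.

### 6.2 Sampling with $\mu n$ points, $\mu\ge2$

By [AKW], for fixed small $\varepsilon$ and large $n$, there is an $n$-vertex graph for which every $(1+\varepsilon)$-cut sparsifier has at least $cn/\varepsilon^2$ edges. Let $X$ be its space of gradients, viewed in $L_p$ of its edge set. Then $\dim X\le n$.

The gradient of an indicator function takes values in $\{0,\pm1\}$. So a sampling embedding of $X$ with distortion $D$ gives a cut sparsifier with approximation ratio $D^p$. Taking $\varepsilon=c'/\sqrt\mu$, with $c'$ small, shows that $D_p(\mu)^p\ge1+c'/\sqrt\mu$. This completes the proof of Theorem 1. ∎

### 6.3 Optimality in Theorem 3

Give $\mathbb R^n$ the norm $\|Gz\|_\infty$. Put $k=\lceil\varepsilon n\rceil$, $t=n-k$ and $s=\lceil\varepsilon^{-3}\rceil$. Let $\mathcal N$ be the set of $t\times M$ matrices each of whose rows is an average of $s$ signed coordinate vectors. Then $|\mathcal N|\le(2M)^{sn}$.

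Fix $\Lambda_0\in\mathcal N$. Since $\|\Lambda_0\|_{\mathrm{HS}}^2\le n$, its singular values $d_1\ge d_2\ge\cdots$ satisfy $d_i\le\sqrt2$ for $i>n/2$. After an orthogonal change of coordinates in the target, $\Lambda_0G$ has rows $d_i\tilde g_i$, where the $\tilde g_i$ are independent standard Gaussian vectors.

Restrict to the common kernel of $\tilde g_1,\dots,\tilde g_{n/2}$. There the remaining $\tilde g_i$ are rows of a square Gaussian matrix of size $n/2$. By (F7), except with probability $Ce^{-ck^2}$, there is a $3k$-dimensional subspace on which
$$\|\Lambda_0Gz\|_2\le Ckn^{-1/2}\|z\|_2.\tag{14}$$
Since $k^2\gg sn\log(2M)$, with probability tending to one this holds for all $\Lambda_0\in\mathcal N$. Fix such a $G$ in $\mathcal E$.

Suppose that $z_1,\dots,z_t$ satisfy the inequalities of Theorem 3 with upper constant $\rho$. Let $Z$ be the matrix with these columns. The rows of $GZ$ have Euclidean norm at most $\rho$. By (9) with $p=2$, it follows that $\|Z\|_{\mathrm{HS}}\le C\rho$. By Hahn–Banach, there is a $t\times M$ matrix $\Lambda$, with rows of $\ell_1$-norm at most one, such that $\Lambda GZ=\mathrm{Id}$.

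Maurey's empirical method gives $\Lambda_0\in\mathcal N$ whose rows are within Euclidean distance $s^{-1/2}$ of those of $\Lambda$. Thus
$$\|(\Lambda-\Lambda_0)G\|_{\mathrm{HS}}^2\le Cn^2/s\le Ck^3/n .$$
So $(\Lambda-\Lambda_0)G$ has norm at most $Ckn^{-1/2}$ on a subspace of codimension $k$. Intersect that subspace with the one in (14) and with the range of $Z$, which also has codimension $k$. We obtain a $k$-dimensional space of vectors $a\in\mathbb R^t$ on which
$$\|a\|_2=\|\Lambda GZa\|_2\le Ckn^{-1/2}\|Za\|_2 .$$
Therefore $\|Z\|_{\mathrm{HS}}^2\ge cn/k$, and $\rho\ge c\varepsilon^{-1/2}$. ∎
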